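\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Fs}{\mathcal F_{\mathrm s}}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\SO}{SO}
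\DeclareMathOperator{\SU}{SU}

\begin{document}
\title[Prescribed Jones indices and one-sided fundamental group]
{II$_1$ factors with prescribed Jones indices and one-sided fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq4$ be an integer. We show that a set $S\subset(k,k+1)$ is the set of
indices in this interval of the irreducible subfactors of some separable II$_1$
factor if and only if $S$ is analytic. We also determine all one-sided
fundamental groups of separable II$_1$ factors: they are $(0,\infty)$ and the
analytic unital subsemirings of $[1,\infty)$. In particular, both invariants can
fail to be Borel.

The two results come from one construction. It turns the symmetries of a
countable family of bimodules over a semifinite von Neumann algebra into the
category of all embeddings of a II$_1$ factor in its amplifications.
\end{abstract}

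\maketitle
\tableofcontents

\section*{Introduction}
Several invariants of a II$_1$ factor $M$ are sets of real numbers. The oldest is
the fundamental group $\mathcal F(M)=\{t>0\mid M\cong M^t\}$ of Murray and von
Neumann. Jones \cite{Jo83} added the sets
\[\cI(M)=\{[M:N]<\infty\}\quad\text{and}\quad
\cC(M)=\{[M:N]<\infty\mid N'\cap M=\C\},\]
where $N$ runs over the subfactors of $M$. Ioana \cite{Io11} added the one-sided
fundamental group
\[\Fs(M)=\{t>0\mid M\text{ embeds unitally into }M^t\}.\]
For each invariant one would like to know which sets occur when $M$ is
separable.

For the fundamental group, Popa and Vaes \cite{PV10} found the first uncountable
examples other than $(0,\infty)$, and they observed that $\mathcal F(M)$ is
always a Borel set. Deprez \cite{De10} made such examples explicit. His method
identifies the symmetries of a factor with the centralizer of a group action. It
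is also the basis of Vaes' theorem that all second countable locally compact
groups are outer automorphism groups \cite{Va24}.

Less is known about the other invariants. Jones proved that $\cI(M)$ is contained
in $\{4\cos^2(\pi/n)\mid n\geq3\}\cup[4,\infty)$. All of these values belong to
$\cC(L\mathbb F_\infty)$, see \cite{Po93,SU02,PS03}. At the other extreme, Vaes
\cite{Va09} constructed a factor with $\cC(M)=\{1\}$. Many sets of integers were
realized as $\cC(M)$ in \cite{FV10,DV11}, and Falgui\`eres and Raum \cite{FR13}
realized the finite sets that come from fusion categories. Popa and Vaes
\cite{PV22} showed that every countable unital subsemiring of $[1,\infty)$ is a
one-sided fundamental group, see also \cite{De13}. As far as we know, every
computation of $\cC(M)$ or $\Fs(M)$ in the literature gives either a countable
set or the largest possible set.

We solve the realization problem for $\Fs(M)$. Apart from $(0,\infty)$, the sets
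that occur are exactly the analytic subsets of $[1,\infty)$ that contain $1$ and
are closed under sums and products. For $\cC(M)$ and $\cI(M)$ we solve the problem
between any two consecutive integers $k,k+1\geq4$. There the only restriction is
again that the set is analytic. So the indices between $4$ and $5$ of the
irreducible subfactors of a II$_1$ factor can form any given Cantor set, any given
subinterval, or a set that is not Borel.

We do not describe the sets $\cC(M)$ on the whole half-line, and we obtain no
information about the hyperfinite factor. Our factors come from an inductive
construction and are not explicit.

\section*{An overview of the construction}
Recall that a set of real numbers is analytic if it is empty or a continuous
image of $\N^\N$. Every Borel set is analytic. Our main results are the
following.

\begin{lettertheorem}[see also theorem \ref{thm:index}]\label{thm:A}
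Let $k\geq4$ be an integer and let $S\subset(k,k+1)$. The following are
equivalent.
\begin{itemize}
\item $S$ is analytic.
\item $S=\cC(M)\cap(k,k+1)$ for some separable II$_1$ factor $M$.
\item $S=\cI(M)\cap(k,k+1)$ for some separable II$_1$ factor $M$.
\end{itemize}
\end{lettertheorem}

\begin{lettertheorem}[see subsection \ref{sub:onesided}]\label{thm:B}
A set $S\subset(0,\infty)$ is the one-sided fundamental group of a separable
II$_1$ factor if and only if either $S=(0,\infty)$, or $S$ is an analytic subset
of $[1,\infty)$ with $1\in S$, $S+S\subset S$ and $S\cdot S\subset S$.
\end{lettertheorem}

The input of our construction is a properly infinite von Neumann algebra $B$ with
a semifinite trace, and a countable family of $B$-bimodules $K_j$. We call the
family \emph{ergodic} if the scalars are the only central elements of $B$ whose
left and right actions agree on every $K_j$. We consider the trace scaling
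endomorphisms of $B$, each together with a lift to every $K_j$. They form a
C$^*$-tensor category $\cS(B;(K_j))$, see definition \ref{def:lift}.

\begin{lettertheorem}[see theorem \ref{thm:bimodules}]\label{thm:C}
For every countable ergodic family $(K_j)$ there is a separable II$_1$ factor $M$
such that $\cS(B;(K_j))$ is equivalent to the category of all $M$-bimodules of
finite right dimension. The scaling constant corresponds to the right dimension.
\end{lettertheorem}

If the $K_j$ are given by trace preserving automorphisms, the invertible objects
give back Deprez' formula for $\mathcal F(M)$ in terms of a centralizer in
$\operatorname{Out}(B)$. We need both the arbitrary bimodules and the
non-invertible objects.

To prove theorem \ref{thm:C}, we encode the $K_j$ by subalgebras of one of
Shlyakhtenko's semicircular systems \cite{Sh99}. We make these subalgebras into
relative commutants of parts of an algebra $Q$ that is generated by copies of one
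property (T) factor $P$. It remains to force every endomorphism to be trivial on
these copies. By the separability argument that goes back to Connes \cite{Co80},
only countably many unwanted embeddings $\theta$ of $P$ have to be excluded. We
find an abelian $D\subset P$ that is in general position with respect to all the
$\theta(D)$. Then we adjoin a large factor that commutes with $D$, while the
relative commutants of the $\theta(D)$ do not grow. As in \cite{De10}, the large
factor comes from Ozawa's theorem \cite{Oz04}. Relative commutants are controlled
as in \cite{IPP08}, and $D$ is built in the manner of Popa's constructions of
maximal abelian subalgebras \cite{Po81,Po19}.

In the applications, $B$ is of type I. An analytic set is the set of limits of
real labels along the branches of a tree. Each branch acts by translation on a
Gaussian space of convergent sequences. This use of a quasi-invariant measure is
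in the spirit of Aaronson and Nadkarni \cite{AN87}. For each level of the tree we
add a bimodule that restricts the translations that a symmetry can use. For
theorem \ref{thm:B}, they must be positive combinations of branches. For theorem
\ref{thm:A}, they must be the weights of a representation of a product of copies
of $\SO(3)$. The weights of the quantum group $\SO_q(3)$ do not depend on $q$, so
one countable family of bimodules serves for uncountably many values of $q$.
Subfactors were obtained from $\SU_q(2)$ and free probability in \cite{SU02}, for
one value of $q$ at a time.

\section{Preliminaries and notations}
Hilbert spaces and preduals are separable. Traces are faithful, normal and
semifinite. Homomorphisms are normal $*$-homomorphisms that need not be unital.
If $D\subset M$ is a unital subalgebra on which $\Tr$ is semifinite, then $E_D$ is
the trace preserving conditional expectation. A \emph{finite corner} of $M$ is an
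algebra $pMp$ with $0<\Tr(p)<\infty$. An \emph{intertwiner} from a homomorphism
$\theta:P\to M$ to a homomorphism $\theta':P\to M$ is an element
$v\in\theta'(1)M\theta(1)$ with $v\theta(a)=\theta'(a)v$ for all $a\in P$. Scalar
products are written $(\xi|\eta)$, and $\N$ contains $0$.

\subsection{Endomorphisms and bimodules}\label{sub:dictionary}
Let $(B,\Tr)$ be properly infinite. Every $B$-bimodule is isomorphic to
$X_\psi=\psi(1)L^2(B)$, with $a\cdot\xi\cdot b=\psi(a)\xi b$, for some endomorphism
$\psi$ of $B$. Bimodular maps correspond to intertwiners. We have
$X_\psi\otimes_BK=\psi(1)K$ for every bimodule $K$, and in particular
$X_\psi\otimes_BX_\varphi=X_{\varphi\psi}$.

We write $\cS(B)$ for the set of endomorphisms with
$\Tr\circ\psi=\Mod(\psi)\Tr$ for some $\Mod(\psi)\in[0,\infty)$. It is a
C$^*$-tensor category with $\psi\otimes\varphi=\varphi\psi$. A \emph{conjugate} of
$\psi$ is an object $\bar\psi$ with morphisms $r:\mathrm{id}\to\bar\psi\psi$ and
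$\bar r:\mathrm{id}\to\psi\bar\psi$ such that
\begin{equation}\label{eq:conj}
\psi(r^*)\bar r=\psi(1)\quad\text{and}\quad\bar\psi(\bar r^*)r=\bar\psi(1).
\end{equation}
In that case we set $\Phi(x)=r^*\bar\psi(x)r$. Note that
$\Phi(\psi(a)x\psi(b))=a\Phi(x)b$.

Suppose that $B$ is a II$_\infty$ factor and that $M$ is a finite corner of $B$.
Then $\cS(B)$ is equivalent to the category of $M$-bimodules of finite right
dimension, and $\Mod$ is the right dimension. So $\Fs(M)$ is the set of nonzero
values of $\Mod$. The finite index bimodules are the objects with a conjugate.

\subsection{Intertwining by bimodules}
Let $D\subset M$ be a properly infinite unital subalgebra on which $\Tr$ is
semifinite, and let $P\subset pMp$ be a unital subalgebra of a finite corner. We
use Popa's criterion \cite[theorem 2.1]{Po06}, in the semifinite form of
\cite[lemma 2.2]{HR11}. It says that exactly one of the following holds.
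\begin{itemize}
\item There are a homomorphism $\rho$ from $P$ into a finite corner of $D$ and a
nonzero $v\in pM$ with $av=v\rho(a)$ for all $a\in P$. We write $P\prec_MD$.
\item There are unitaries $u_n\in P$ with $\|E_D(xu_ny)\|_2\to0$ for all
$x,y\in M$. We write $P\nprec_MD$.
\end{itemize}
The next lemma is a form of \cite[theorem 1.1]{IPP08}. Recall that
$L^2(\langle M,e_D\rangle)=L^2(M)\otimes_DL^2(M)$.

\begin{lemma}\label{lem:mixing}
Assume that $P\nprec_MD$, and let $K$ be a $D$-$M$ bimodule.
\begin{enumerate}
\item If $\rho:P\to M$ is a homomorphism and $\xi\in pL^2(M)\otimes_DK$ satisfies
$a\xi=\xi\rho(a)$ for all $a\in P$, then $\xi=0$.
\item Let $M\subset\widetilde M$ be a trace preserving inclusion such that the
$M$-bimodule $L^2(\widetilde M)\ominus L^2(M)$ is contained in $L^2(M)\otimes_DK$.
Then $P'\cap p\widetilde Mp\subset M$ and $P\nprec_{\widetilde M}D$.
\end{enumerate}
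\end{lemma}
\begin{proof}
Take $u_n$ as above. For $x,y\in M$ and $\zeta,\zeta'\in K$ we have
\[\bigl|\bigl(u_nx\otimes\zeta\rho(u_n^*)\,\big|\,y\otimes\zeta'\bigr)\bigr|
\leq\|E_D(y^*u_nx)\zeta\|\,\|\zeta'\|\to0 .\]
So $\xi=u_n\xi\rho(u_n^*)$ tends weakly to $0$, which proves (1). Suppose that
$v\in p\widetilde M$ satisfies $av=v\rho(a)$ with $\rho:P\to M$. By (1) we have
$v-E_M(v)=0$. Both statements of (2) follow.
\end{proof}

\subsection{Amalgamated free products and semicircular systems}\label{sub:free}
An algebra $M$ that is generated by $D$ and by elements $x_i$ is determined by the
$D$-valued $*$-moments of the $x_i$. So if $\psi\in\cS(D)$, and if the moments of
$y_i\in\psi(1)M\psi(1)$ with coefficients in $\psi(D)$ are the images under $\psi$
of the moments of the $x_i$, then $x_i\mapsto y_i$ extends $\psi$ to an element of
$\cS(M)$ that commutes with $E_D$.

In particular, let $M=M_1*_DM_2$ be an amalgamated free product with respect to
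trace preserving expectations. If $\psi_i\in\cS(M_i)$ commute with $E_D$ and agree
on $D$, then they have a common extension in $\cS(M)$. It maps reduced words to
reduced words, so it commutes with $E_D$ and the $E_{M_i}$. The same holds for
countably many $M_i$. We also use that
\begin{equation}\label{eq:afp}
L^2(M)\ominus L^2(M_1)=L^2(M_1)\otimes_D(L^2(M_2)\ominus L^2(D))\otimes_DK
\end{equation}
for some $D$-$M_1$ bimodule $K$.

Let $K$ be a bimodule over $(B,\Tr)$. Right bounded vectors have a $B$-valued inner
product $\langle\cdot,\cdot\rangle$, and left bounded vectors have a $B$-valued
inner product $[\cdot,\cdot]$. They are determined by
\[\Tr(\langle\eta,\xi\rangle b)=(\xi b|\eta)\quad\text{and}\quad
\Tr(b[\xi,\eta])=(b\xi|\eta).\]
The vectors that are bounded on both sides form a dense subspace $K^\circ$.

Let $H$ be a $B$-bimodule with an anti-unitary involution $J$ such that
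$J(a\xi b)=b^*(J\xi)a^*$. On the Fock space
$L^2(B)\oplus\bigoplus_{n\geq1}H^{\otimes_Bn}$, consider the creation operators
$c(\xi)$ and set $s(\xi)=c(\xi)+c(J\xi)^*$ for $\xi\in H^\circ$. Let $N$ be
generated by $B$ and the $s(\xi)$. Compression to $L^2(B)$ is a faithful
expectation $E_B$, the weight $\Tr\circ E_B$ is a trace, and $L^2(N)$ is the Fock
space, with $s(\xi)$ corresponding to $\xi$. The $B$-valued moments are sums over
non-crossing pairings, with covariance $E_B(s(\xi)s(\eta))=\langle J\xi,\eta\rangle$.
See \cite{Sh99,PS03} and \cite[section 3]{KV17}. The semifinite case follows from
the finite case by cutting with projections of finite trace in $B$.

\subsection{Two results on groups}
\begin{lemma}[see {\cite[theorem 2]{Oz04}}]\label{lem:ozawa}
For every semifinite $(N,\Tr)$ there is a finitely generated ICC group $\Sigma$
such that $L\Sigma$ has no nonzero homomorphism into a finite corner of $N$.
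\end{lemma}
\begin{proof}
Take a finite projection $e\in N$ with central support $1$, and embed $eNe$ in a
II$_1$ factor $P$. Every finite corner of $N$ has a nonzero direct summand that
embeds unitally in some $P^t$, and hence in $P^t\ovt R^{1/t}\cong P\ovt R$. Here $R$
is the hyperfinite II$_1$ factor. By Ozawa's theorem, some finitely generated
group $G$ is not isomorphic to a group of unitaries in $P\ovt R$. Take
$\Sigma=G*\Z$.
\end{proof}

\begin{lemma}[see {\cite[theorem 1.1]{AMO07}}]\label{lem:amo}
Every finitely generated group $\Lambda$ is contained in a property (T) group
$\Gamma$ in which it is almost malnormal, i.e.\ $g\Lambda g^{-1}\cap\Lambda$ is
finite for all $g\in\Gamma\setminus\Lambda$.
\end{lemma}
\begin{proof}
By the cited theorem, an infinite hyperbolic group with property (T) has a
quotient that is relatively hyperbolic with $\Lambda$ as a peripheral subgroup.
Peripheral subgroups are almost malnormal \cite[theorem 1.4]{Os06}.
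\end{proof}

\section{An abelian subalgebra in general position}
In this section $(M,\Tr)$ is semifinite and $(P,\tau)$ is a II$_1$ factor,
unitally contained in $M$. We assume that $B=P'\cap M$ is properly infinite and
that $\Tr$ is semifinite on $B$. Then $E_B|_P=\tau$, so $B$ and $P$ generate
$B\ovt P$. We call a nonzero homomorphism from $P$ into a finite corner of $M$
\emph{exotic} if it has no nonzero intertwiner in $M$ with the inclusion
$P\subset M$.

\begin{proposition}\label{prop:generic}
Let $\theta_j$ be countably many exotic homomorphisms with $\theta_j(P)\nprec_MB$.
Let $P_j$ be countably many subalgebras of finite corners of $M$ with
$P_j\nprec_MB$. Then there is an abelian subalgebra $D\subset P$ such that
\[\theta_j(D)\nprec_MB\ovt D\quad\text{and}\quad P_j\nprec_MB\ovt D
\quad\text{for all }j.\]
\end{proposition}
\begin{proof}
By a partition we mean a finite family of nonzero projections in $P$ with sum
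$1$. The first step is Popa's argument from \cite{Po81}.

\emph{Step 1: let $H$ be a $P$-bimodule without nonzero central vectors, let
$\xi\in H$ and $\delta>0$. Every partition has a refinement $(r_i)$ with
$\|\sum_ir_i\xi r_i\|\leq\delta$.}

Let $(q_i)$ be a partition and put $P_0=\bigoplus_iq_iPq_i$. Suppose that $\zeta$ is
$P_0$-central. Fix $i$ and take partial isometries $v_1=q_i,v_2,\dots,v_n$ in $P$
with $v_l^*v_l\leq q_i$ and $\sum v_lv_l^*=1$. Then $\sum v_l\zeta v_l^*$ is
$P$-central, so $q_i\zeta q_i=0$. Hence $\zeta=0$.

Assume that $\eta=\sum q_i\xi q_i$ is nonzero. By the previous paragraph, the closed
convex hull of the vectors $v\eta v^*$, for unitaries $v\in P_0$, contains $0$. So
$\|v\eta v^*-\eta\|>\|\eta\|$ for some such $v$, which we may take with finite
spectrum. Refine $(q_i)$ by the spectral projections of $v$, and let $\eta'$ be the
corresponding vector. It is an orthogonal projection of $\eta$ that commutes with
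$v$. So $\|\eta\|<2\|\eta-\eta'\|$ and $\|\eta'\|^2\leq\frac34\|\eta\|^2$. Iteration
proves step 1. Further refinement does not increase the norm, so we can treat
finitely many vectors and bimodules at once.

\emph{Step 2: let $D_0\subset P$ be finite dimensional and abelian, and let
$\varepsilon>0$. Given finitely many $j$, finitely many $x,y\in M$ and finitely
many $z\in L^2(M)$, there is a self-adjoint unitary $u\in D_0'\cap P$ with
$\tau(uD_0)=0$ and}
\[\|E_B(uz)\|_2<\varepsilon,\qquad\|E_B(x\theta_j(u)y)\|_2<\varepsilon,\qquad
\|E_B(ux\theta_j(u)y)\|_2<\varepsilon.\]

Write $\theta=\theta_j$ and $p=\theta(1)$, and assume that $\|x\|,\|y\|\leq1$. The
$P$-bimodule $L^2(M)p$, with right action through $\theta$, has no nonzero central
vectors because $\theta$ is exotic. The $P$-bimodule $pL^2(\langle M,e_B\rangle)p$,
with both actions through $\theta$, has none by lemma \ref{lem:mixing}(1). It
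contains $\xi=px^*e_Bxp$ and $\eta=pye_By^*p$. Step 1 gives a partition $(r_i)$ that
refines the minimal projections of $D_0$ and satisfies, for all the given data,
\[\tau(r_i)\leq\delta,\qquad\Bigl\|\sum_ir_ix\theta(r_i)\Bigr\|_2\leq\delta,\qquad
\Bigl\|\sum_i\theta(r_i)\xi\theta(r_i)\Bigr\|_2\leq\delta.\]
Choose self-adjoint unitaries $s_i\in r_iPr_i$ of trace zero. The last two
inequalities also hold with $s_i$ instead of $r_i$, because $\sum s_i$ is unitary.
Set $u=\sum\epsilon_is_i$, with independent uniform random signs $\epsilon_i$. Then
$u$ commutes with $D_0$ and $\tau(uD_0)=0$.

The $\tau(r_i)^{-1/2}s_i$ are orthonormal over $B$, so Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\mathbb E\|E_B(uz)\|_2^2=\sum_i\|E_B(s_iz)\|_2^2\leq\delta\|z\|_2^2
\quad\text{for all }z\in L^2(M).
\end{equation}
Next,
\[\mathbb E\|E_B(x\theta(u)y)\|_2^2=\sum_i\|E_B(x\theta(s_i)y)\|_2^2
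=\Bigl(\sum_i\theta(s_i)\xi\theta(s_i)\,\Big|\,\eta\Bigr)\leq\delta\|\eta\|_2 .\]
Finally, put $c_{il}=E_B(s_ix\theta(s_l)y)$, so that
$E_B(ux\theta(u)y)=\sum_ic_{ii}+\sum_{i\neq l}\epsilon_i\epsilon_lc_{il}$. The first
sum has $2$-norm at most $\delta$. For the second sum, (\ref{eq:bessel}) gives
\[\mathbb E\Bigl\|\sum_{i\neq l}\epsilon_i\epsilon_lc_{il}\Bigr\|_2^2
\leq2\sum_{i,l}\|c_{il}\|_2^2\leq2\delta\sum_l\|\theta(s_l)\|_2^2=2\delta\Tr(p).\]
If $\delta$ is small enough, some choice of signs satisfies all requirements.

\emph{Step 3: construction of $D$.}

Let $(x_m)$ be $*$-strongly dense in the unit ball of $M$. We inductively choose
commuting self-adjoint unitaries $u_n\in P$ such that the group $G_n$ generated by
$u_1,\dots,u_n$ is an orthonormal set of $2^n$ elements. We also choose unitaries
$a_{j,n}\in P_j$, and we write
\[F_n=\{x_l\theta_j(u_n)x_m,\ x_la_{j,n}x_m\mid j,l,m\leq n\}.\]
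We require that
\begin{align*}
\sum_{g\in G_{n-1}}\|E_B(gz)\|_2^2&<2^{-n}\quad\text{for }z\in F_n,\\
\sum_{g\in G_{n-1}}\|E_B(u_ngz)\|_2^2&<2^{-n}\quad\text{for }z\in F_1\cup\dots\cup F_n .
\end{align*}
To achieve this, first choose the $a_{j,n}$, using $P_j\nprec_MB$. Then choose
$u_n$ by step 2.

Let $D$ be generated by the $u_n$. It has the orthonormal basis $\bigcup_nG_n$. So
for $z\in F_n$ we get
\[\|E_{B\ovt D}(z)\|_2^2=\sum_g\|E_B(gz)\|_2^2\leq3\cdot2^{-n}.\]
For a contraction $a$ in a finite corner $pMp$ and contractions $x,y\in M$, we have
$\|xay-x_lax_m\|_2\leq\|(x-x_l)p\|_2+\|p(y-x_m)\|_2$. Therefore the sequences
$(\theta_j(u_n))_n$ and $(a_{j,n})_n$ satisfy Popa's criterion.
\end{proof}

\section{The case of a family of subalgebras}
\begin{theorem}\label{thm:subalgebras}
Let $(N,\Tr)$ be semifinite. Let $B\subset N$ be a properly infinite unital
subalgebra on which $\Tr$ is semifinite, with $B\cap N'=\C$. Let
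$B\subset N_i\subset N$ be countably many intermediate subalgebras. Denote by $\cS$
the category of all $\psi\in\cS(N)$ that commute with $E_B$ and with every
$E_{N_i}$, where the morphisms are the intertwiners that belong to $B$.

Then there is a trace preserving inclusion of $N$ in a II$_\infty$ factor $M$, and
there are extensions $\tilde\psi\in\cS(M)$ of the $\psi\in\cS$, such that
$\psi\mapsto\tilde\psi$ is an equivalence of C$^*$-tensor categories
$\cS\to\cS(M)$.
\end{theorem}
\begin{proof}
We may assume that $N_0=B$ and $N_1=N$. Apply lemma \ref{lem:ozawa} to $B$ to get a
group $\Sigma$. Apply lemma \ref{lem:amo} to $\Lambda=\Sigma*\Z$ to get a property
(T) group $\Gamma$. Both $\Lambda$ and $\Sigma$ are almost malnormal in $\Gamma$.

We construct increasing sequences $Q_k\subset M_k$, where $M_k$ is semifinite,
$Q_k$ commutes with $B$, and $E_B(Q_k)=\C$. So $E_B$ restricts to a tracial state
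on $Q_k$. We also keep a growing countable list of \emph{protected} subalgebras.
Every algebra $A$ that is protected at stage $k$ lies in a finite corner of $M_k$
and satisfies $A\nprec_{M_k}B$.

\emph{Step 1: the algebra $M_0$.}

Put $R_0=L\Sigma$ and let the other $R_i$ be arbitrary II$_1$ factors. Let $M_0$ be
the free product, amalgamated over $N$, of the algebras $N*_{N_i}(N_i\ovt R_i)$.
Let $Q_0$ be generated by the $R_i$. By freeness, $E_N(Q_0)=\C$.

Fix nonzero projections $e_n\in B$ of finite trace that increase to $1$. For each
$i$, the algebra $M_0$ is a free product of $N_i\ovt R_i$ with another algebra,
amalgamated over $N_i$. Clearly $e_nR_i\nprec_{N_i\ovt R_i}N_i$. By (\ref{eq:afp})
and lemma \ref{lem:mixing}(2), we have $e_nR_i\nprec_{M_0}B$ and
$e_n(R_i'\cap M_0)e_n\subset N_i\ovt R_i$. It follows that $R_i'\cap M_0=N_i$. We
protect all the $e_nR_i$.

\emph{Step 2: the algebra $M$.}

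Every further stage has the form
\[M_{k+1}=M_k*_{B\ovt C}(B\ovt\widetilde C),\qquad Q_{k+1}=Q_k\vee\widetilde C,\]
where $C\subset Q_k$ and where $C\subset\widetilde C$ is an inclusion of tracial
algebras. Since $E_{B\ovt C}$ restricts to $E_C$ on $Q_k$ and on $\widetilde C$, we
get $Q_{k+1}=Q_k*_C\widetilde C$ and $E_B(Q_{k+1})=\C$. At each stage we check that
lemma \ref{lem:mixing}(2) applies to all protected algebras. So they remain
protected, and their relative commutants do not grow. In particular
$R_i'\cap M_k=N_i$ for all $k$. We use two operations.

\emph{Adding blocks for a unitary $u\in Q_k$.} First take
$C=L\Sigma\subset\widetilde C=L\Gamma$. The generator $w$ of $\Z\subset\Lambda$ in
this copy of $\Gamma$ is a Haar unitary that is free from $Q_k$. So the same holds
for $uw$, and $L\Sigma$ and $uw$ generate a copy of $L\Lambda$. In the next stage we
take this copy as $C$, and a second copy of $L\Gamma$ as $\widetilde C$. We call the
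two copies of $L\Gamma$ \emph{blocks}. Both contain $L\Sigma$, and $u$ lies in the
algebra that they generate.

By almost malnormality, $L^2(\widetilde C)\ominus L^2(C)$ is in both cases contained
in a multiple of the coarse $C$-bimodule. So (\ref{eq:afp}) shows that lemma
\ref{lem:mixing}(2) applies with $B$ in the role of $D$. Note that every block
$P\subset M_k$ satisfies $P'\cap M_k=B$. In particular $P$ is a II$_1$ factor.

\emph{Marking a block $P\subset Q_k$.} Fix a finite Kazhdan set of $\Gamma$ that
contains the identity. Give the set of exotic homomorphisms $P\to M_k$ the metric
of $\|\cdot\|_2$-convergence on this set. It is separable, so it has a countable
dense subset $\{\theta_j\}$. We say that the $\theta_j$ are \emph{listed}. If
$\theta$ is exotic and $\theta_j$ is close to $\theta$, then $\theta(1)\theta_j(1)$ is
an almost invariant vector for the representation
$\xi\mapsto\theta(g)\xi\theta_j(g)^*$ on $\theta(1)L^2(M_k)\theta_j(1)$. By property
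(T) and polar decomposition, every exotic homomorphism has a nonzero intertwiner
in $M_k$ with some $\theta_j$.

Since $L\Sigma\subset P$, the choice of $\Sigma$ gives $\theta_j(P)\nprec_{M_k}B$.
Apply proposition \ref{prop:generic} to the $\theta_j$ and the protected algebras,
to get $D\subset P$. By lemma \ref{lem:ozawa}, take a II$_1$ factor $T$ without
nonzero homomorphisms into finite corners of $M_k$. Set
$C=D\subset\widetilde C=D\ovt T$, and add the $\theta_j(D)$ to the protected
algebras. Lemma \ref{lem:mixing}(2) applies with $B\ovt D$ in the role of $D$.

Choose a countable generating set of unitaries in every $Q_k$. We order the
operations so that blocks are added for each of these unitaries, and so that
every block is marked infinitely often. Let $Q\subset M$ be the inductive limits,
with respect to the expectations $E_B$. Then $Q$ is generated by the blocks.
Applying the expectations $E_{M_l}$, we see that the relative commutant in $M$ of
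an algebra that is protected at stage $k$ lies in $M_k$. Hence
\[R_i'\cap M=N_i\quad\text{and}\quad(L\Sigma)'\cap M=Q'\cap M=B.\]
The center of $M$ lies in $B\cap N'=\C$. So $M$ is a II$_\infty$ factor.

\emph{Step 3: every $\psi\in\cS$ has a unique extension $\tilde\psi\in\cS(M)$ with
$\tilde\psi(x)=\psi(1)x$ for all $x\in Q$.}

Uniqueness holds because $N$ and $Q$ generate $M$. By subsection \ref{sub:free}, the
maps $\psi$ and $\psi|_{N_i}\otimes\mathrm{id}$ extend to $M_0$. Suppose that $\psi$
has been extended to $M_k$, that it commutes with $E_B$, and that $\psi(x)=\psi(1)x$
on $Q_k$. For $x\in M_k$ and $c\in C$ we have
\[E_B\bigl(cE_{B\ovt C}(\psi(x))\bigr)=E_B(\psi(cx))=\psi(E_B(cx))
=E_B\bigl(c\,\psi(E_{B\ovt C}(x))\bigr).\]
So $\psi$ commutes with $E_{B\ovt C}$, and we can extend it to $M_{k+1}$ using
$\psi|_B\otimes\mathrm{id}$ on $B\ovt\widetilde C$. The extensions intertwine the
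$B$-valued moments, so they pass to the limit.

The map $\psi\mapsto\tilde\psi$ preserves composition. An intertwiner between two
extensions commutes with $Q$, so it lies in $B$. Conversely, a morphism of $\cS$
intertwines the extensions on $N$ and on $Q$. So our functor is fully faithful.

\emph{Step 4: every nonzero homomorphism $\theta$ from a block $P$ into a finite
corner of $M$ has a nonzero intertwiner with the inclusion or with a listed
homomorphism.}

Put $p=\theta(1)$ and $\xi_k=pe_{M_k}p\in L^2(\langle M,e_{M_k}\rangle)$. For
$g\in\Gamma$ we have
\[(\theta(g)\xi_k\theta(g)^*|\xi_k)=\|E_{M_k}(\theta(g))\|_2^2\to\Tr(p).\]
By property (T), the space $pL^2(\langle M,e_{M_k}\rangle)p$ has a nonzero
$\theta(P)$-central vector when $k$ is large. Lemma \ref{lem:mixing}(1) gives
$\theta(P)\prec_MM_k$. So there is a nonzero intertwiner $v$ from $\rho$ to $\theta$,
where $\rho$ maps $P$ into a finite corner of $M_k$. Increasing $k$, we may assume
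that $P$ is marked at stage $k$.

Every nonzero direct summand of $\rho$ in $M_k$ has a nonzero intertwiner with the
inclusion or with a listed $\theta_j$. So the left supports of the intertwiners
$y\in M_k$ from these homomorphisms to $\rho$ have supremum $\rho(1)$. Hence
$vy\neq0$ for one of them.

\emph{Step 5: let $\psi\in\cS(M)$ and let $P$ be a block. There is a partial
isometry $v_P\in M$ with $v_Pv_P^*=\psi(1)$ and $\psi(a)v_P=v_Pa$ for all $a\in P$.}

Take a projection $e\in B$ of finite trace and set $\theta(a)=\psi(ea)$. Suppose that
a nonzero partial isometry $v$ is an intertwiner from a listed $\theta_j$ to
$\theta$. Let $k$, $D$ and $T$ belong to the stage at which $\theta_j$ was listed.
The finite algebra
\[\mathcal A=\theta(D)'\cap\psi(e)M\psi(e)\]
contains $f=vv^*$, and it contains $\psi(eT)$ unitally. Since $\theta_j(D)$ is
protected, $v^*\mathcal Av$ lies in a finite corner of $M_k$. Take $n$ and a nonzero
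central projection $c\in\mathcal A$ on which the center-valued trace of $f$ is at
least $1/n$. Then $\mathcal Ac$ embeds in $M_n(\C)\otimes f\mathcal Af$, and hence in
a finite corner of $M_k$. This contradicts the choice of $T$.

By step 4, every nonzero direct summand of $\theta$ now has a nonzero intertwiner
with the inclusion. Write $1$ as a sum of projections like $e$. A maximality
argument gives partial isometries $v_m$ with $\psi(a)v_m=v_ma$ for $a\in P$ and
$\sum v_mv_m^*=\psi(1)$. Take isometries $s_m\in B$ with orthogonal ranges and set
$v_P=\sum v_ms_m^*$.

\emph{Step 6: every $\psi\in\cS(M)$ is isomorphic to one of the extensions.}

Fix one block $P_0$ and replace $\psi$ by $v_{P_0}^*\psi(\cdot)v_{P_0}$. Then
$\psi(1)\in B$ and $\psi(a)=\psi(1)a$ for $a\in L\Sigma$. Apply step 5 to this new
$\psi$ and to an arbitrary block $P$. The element $v_P$ commutes with $L\Sigma$, so
it lies in $B$ and commutes with $P$. Hence $\psi(a)=\psi(1)a$ on $P$, and therefore
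on $Q$.

For $x\in M\cap L^2(M)$, the element $E_{N_i}(x)$ is the vector of minimal norm in
the closed convex hull of the conjugates of $x$ by unitaries of $R_i$. The map
$\psi$ commutes with these conjugations and is a multiple of an isometry on
$L^2(M)$. So $\psi$ commutes with every $E_{N_i}$, including $E_B$ and $E_N$. Hence
$\psi|_N\in\cS$, and $\psi$ is its extension.
\end{proof}

\section{The case of a family of bimodules}
In this section $(B,\Tr)$ is properly infinite and $(K_j)$ is a countable family of
$B$-bimodules. Tensor products of bimodules are taken over $B$.

\begin{definition}\label{def:lift}
A lift of $\psi\in\cS(B)$ to a bimodule $K$ is a linear map $V:K^\circ\to K^\circ$
with
\[V(a\xi b)=\psi(a)V(\xi)\psi(b),\quad
\langle V\eta,V\xi\rangle=\psi(\langle\eta,\xi\rangle),\quad
[V\xi,V\eta]=\psi([\xi,\eta]).\]
The objects of $\cS(B;(K_j))$ are the $\psi\in\cS(B)$ together with a lift $V_j$ to
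every $K_j$. The morphisms from $(\psi,(V_j))$ to $(\psi',(V_j'))$ are the
intertwiners $v$ from $\psi$ to $\psi'$ that satisfy $vV_j(\xi)=V_j'(\xi)v$ and
$V_j(\xi)v^*=v^*V_j'(\xi)$ for all $j$ and $\xi$. The tensor product is given by
composition, as in $\cS(B)$.
\end{definition}

\begin{theorem}[see also theorem \ref{thm:C}]\label{thm:bimodules}
If $(K_j)$ is ergodic, there is a II$_1$ factor $M$ such that $\cS(B;(K_j))$ is
equivalent, as a C$^*$-tensor category, to the category of $M$-bimodules of finite
right dimension. The equivalence takes $\Mod$ to the right dimension.
\end{theorem}
\begin{proof}
Put $H_j=K_j\oplus\overline{K_j}$ and $H=\bigoplus_jH_j\otimes_\C\C^2$, with
$J(\xi\otimes v)=\bar\xi\otimes\bar v$. Let $N$ be the associated semicircular
algebra. It is generated by $B$ and the $s(\xi\otimes v)$ with $\xi\in K_j^\circ$.
Ergodicity says that $B\cap N'=\C$. For $v$ in the set
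\[\{e_1,\ e_2,\ e_1+e_2,\ e_1+ie_2\}\subset\C^2,\]
let $N_{j,v}$ be generated by $B$ and the $s(\xi\otimes v)$, $\xi\in K_j^\circ$. Then
$L^2(N_{j,v})$ is the Fock space of
$H_{j,v}=(K_j\otimes v)\oplus(\overline{K_j}\otimes\bar v)$. By theorem
\ref{thm:subalgebras}, it suffices to identify the category $\cS$ of this family
of subalgebras with $\cS(B;(K_j))$.

Let $(\psi,(V_j))$ be an object of $\cS(B;(K_j))$. Set
$V(\xi\otimes v)=V_j\xi\otimes v$ and $V(\bar\xi\otimes v)=\overline{V_j\xi}\otimes v$.
Then $V$ commutes with $J$. Since $\langle\bar\xi,\bar\eta\rangle=[\xi,\eta]$, it
transforms the covariance by $\psi$. So $s(\zeta)\mapsto s(V\zeta)$ extends $\psi$ to
$N$. On the Fock space, the extension maps $\zeta_1\otimes\dots\otimes\zeta_n$ to
$V\zeta_1\otimes\dots\otimes V\zeta_n$. The map $V$ commutes with the projection onto
$H_{j,v}$, so the extension belongs to $\cS$.

Conversely, let $\psi\in\cS$, and view it as an operator on $L^2(N)$. Fix
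$\xi\in K_j^\circ$. For the three real vectors $v$ we can write
\[\psi(\xi\otimes v)=\sum_{n\geq1}\zeta_{v,n}\otimes v^{\otimes n}
\quad\text{with }\zeta_{v,n}\in H_j^{\otimes n}.\]
The left hand side is linear in $v$, while $e_1^{\otimes n}$, $e_2^{\otimes n}$ and
$(e_1+e_2)^{\otimes n}$ are linearly independent when $n\geq2$. So only $n=1$
contributes, and there is one $\zeta\in H_j$ with
$\psi(\xi\otimes v)=\zeta\otimes v$ for all $v\in\C^2$. For $v=e_1+ie_2$ this vector
lies in $H_{j,v}$, which forces $\zeta\in K_j$. Set $V_j\xi=\zeta$. The two inner
products of $x,y\in N\cap L^2(N)$ are $E_B(x^*y)$ and $E_B(xy^*)$, and $\psi$ commutes
with $E_B$. So $V_j$ is a lift of $\psi|_B$.

The two constructions are inverse to each other. They preserve composition and
morphisms.
\end{proof}

We need necessary conditions and sufficient conditions for the existence of
lifts.

\begin{lemma}\label{lem:necessary}
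Let $(\psi,(V_j))$ be an object of $\cS(B;(K_j))$ and put $X=X_\psi$. Then
$K\otimes X$ is contained in $X\otimes K$, for $K=K_j$ and for $K=\overline{K_j}$. If
the object has a conjugate, then $K_j\otimes X\cong X\otimes K_j$.
\end{lemma}
\begin{proof}
In both cases $\psi$ has a lift $V$ to $K$. The formula
$\xi\otimes\eta\mapsto V(\xi)\eta$ defines a bimodular isometry
$K\otimes X\to\psi(1)K$. Suppose that $K=K_j$ and that there is a conjugate, with
lift $\bar V$. For $\zeta\in\psi(1)K^\circ$, equation (\ref{eq:conj}) gives
\[\zeta=\psi(r^*)\bar r\zeta=\psi(r^*)V(\bar V\zeta)\bar r=V(r^*\bar V\zeta)\bar r.\]
So the isometry is onto.
\end{proof}

Let $\cT$ be a rigid C$^*$-tensor category with dimension function $d$. An
\emph{action} of $\cT$ is a unitary tensor functor $U\mapsto X_U$ to the
$B$-bimodules. Equivalently, it is a unitary module structure
$\cH\triangleleft U=\cH\otimes X_U$, given by normal functors, on the category of
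right $B$-modules. For every right module $\cH$, the trace of $B$ induces a trace
$\Tr_\cH$ on $\End(\cH)$. Following \cite{Sc13}, we say that $\Tr$ is a \emph{module
trace} if
\[\Tr_{\cH\triangleleft U}(x)=\Tr_\cH\bigl((1\otimes R^*)(x\otimes1)(1\otimes R)\bigr)
\quad\text{for all positive }x\in\End(\cH\triangleleft U),\]
where $R:1\to U\otimes\bar U$ belongs to a standard solution of the conjugateequations. We say that a bimodule $K$ is \emph{equivariant} if
$\cH\mapsto\cH\otimes K$ is a unitary module functor. This means that there are
bimodular unitaries $c_U:K\otimes X_U\to X_U\otimes K$ that are natural and
multiplicative in $U$.

\begin{lemma}\label{lem:sufficient}\
\begin{enumerate}
\item Let $\psi\in\cS(B)$ satisfy $\psi(B)=\psi(1)B\psi(1)$. If $W:K\to K$ is an
isometry with $W(a\xi b)=\psi(a)W(\xi)\psi(b)$, then $\Mod(\psi)^{1/2}W$ is a lift of
$\psi$.
\item Suppose that $\cT$ acts, that $\Tr$ is a module trace and that every $K_j$ is
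equivariant. Then there is a unitary tensor functor
$U\mapsto(\psi_U,(V_{U,j}))$ from $\cT$ to $\cS(B;(K_j))$, with $X_{\psi_U}\cong X_U$
and $\Mod(\psi_U)=d(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $V=\Mod(\psi)^{1/2}W$. For $b\in B$ we have
\[(V(\xi)\psi(b)|V\eta)=\Mod(\psi)(\xi b|\eta)
=\Tr\bigl(\psi(\langle\eta,\xi\rangle)\psi(b)\bigr).\]
Since $\psi(B)$ is a corner, $V\xi$ is right bounded and has the required inner
products. The same argument applies on the left.

(2) Write $X_U=X_{\psi_U}$ and fix $K=K_j$. Put $\psi=\psi_U$ and
$\bar\psi=\psi_{\bar U}$, and let $r$ be the image of $R$. The module trace
condition says that $\Tr\circ\Phi=\Tr$ on $\psi(1)B\psi(1)$. As $r^*r=d(U)$, it
follows that $\Tr\circ\psi=d(U)\Tr$.

For right bounded $\xi\in K$, the map $L:\eta\mapsto c_U(\xi\otimes\eta)$ from
$\psi(1)L^2(B)$ to $\psi(1)K$ is right modular, and $L^*L=\psi(\langle\xi,\xi\rangle)$
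has finite trace. So $L\eta=V(\xi)\eta$ for a unique right bounded
$V(\xi)\in\psi(1)K\psi(1)$. The map $V$ satisfies the first two identities of
definition \ref{def:lift}. Naturality and multiplicativity of $c$ say that these
maps are compatible with morphisms and with composition. In particular
$\bar V(V\xi)r=r\xi$, where $\bar V$ belongs to $\bar U$.

It remains to check the left inner product. For $x\in\psi(1)B\psi(1)$ and
$\xi,\eta\in K^\circ$, we have
\[\Phi(\langle V\eta,xV\xi\rangle)
=\langle\bar V(V\eta)r,\bar\psi(x)\bar V(V\xi)r\rangle=\langle\eta,\Phi(x)\xi\rangle.\]
Taking traces, we find
\[(xV\xi|V\eta)=\Tr(\Phi(x)[\xi,\eta])=\Tr\bigl(\Phi(x\psi([\xi,\eta]))\bigr)
=\Tr\bigl(x\psi([\xi,\eta])\bigr).\]
So $V\xi$ is left bounded and $[V\xi,V\eta]=\psi([\xi,\eta])$.
\end{proof}

\section{A class of examples built from trees}\label{sect:trees}
Fix a nonempty analytic set $\Xi\subset\R$ and a continuous surjection
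$f:\N^\N\to\Xi$. Let $Z$ be the set of sequences $z=(x_n,q_n)_{n\geq1}$ in $\N\times\Q$
such that $u(z)=f(x_1,x_2,\dots)$ satisfies $|u(z)-q_n|\leq4^{-n}/2$ for all $n$.
Then $u(Z)=\Xi$, and $Z$ is closed in the product of the discrete topologies.
Denote by $z|n$ the initial segment of length $n$, and by $Z_n$ the countable set
of these segments. Perturbing the $q_n$, we choose real numbers $\ell(\sigma)$,
$\sigma\in\bigcup_nZ_n$, that are linearly independent over $\Q$ and satisfy
\begin{equation}\label{eq:labels}
|\ell(z|n)-u(z)|\leq4^{-n}\quad\text{for all }z\in Z\text{ and }n\geq1.
\end{equation}

Write $\delta_\sigma$ for the basis vectors of $\Z^{(Z_n)}$, and put $I_n=\N^{(Z_n)}$.
Define group morphisms $L_n:\Z^{(Z_n)}\to\R^n$ and $\pi:\Z^{(Z_{n+1})}\to\Z^{(Z_n)}$ by
\[L_n(\delta_\sigma)=(\ell(\sigma|1),\dots,\ell(\sigma|n))\quad\text{and}\quad
\pi(\delta_\sigma)=\delta_{\sigma|n}.\]
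Then $L_n$ is injective, and $L_n(\pi(a))$ consists of the first $n$ coordinates of
$L_{n+1}(a)$. To every $k\in I_n$ we attach a finite set $\wt(k)\subset\Z^{(Z_n)}$, in
one of two ways.
\begin{itemize}
\item In the \emph{one-sided variant}, $\wt(k)=\{k\}$.
\item In the \emph{two-sided variant},
$\wt(k)=\{a\mid|a(\sigma)|\leq k(\sigma)\text{ for all }\sigma\}$. These are the weights
of the irreducible representation of $\SO(3)^{Z_n}$ with highest weight $k$.
\end{itemize}

\begin{construction}\label{constr:trees}
Let $\Omega$ be the space of convergent real sequences. Give it the law $\gamma$ of
$(g_0+2^{-n}g_n)_{n\geq1}$, where the $g_n$ are independent standard Gaussians. Let
$(Y,\nu)$ be the disjoint union of
\[Y_0=\R,\qquad Y_\infty=\Omega\times\R,\qquad Y_n=I_n\times\R^n\times\R\quad(1\leq n<\infty).\]
In each case the last coordinate $s$ has the measure $e^sds$. The set $I_n$ has the
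counting measure and $\R^n$ has the Lebesgue measure. For $y=(\omega,s)\in Y_\infty$,
write $\omega(y)=\omega$, $\lim y=\lim_n\omega_n\in Y_0$ and
$p_n(y)=p_n(\omega)=(\omega_1,\dots,\omega_n)$.

Put $A=L^\infty(Y,\nu)$. A measure space $\cY$ with two non-singular maps
$\alpha,\beta:\cY\to Y$ gives an $A$-bimodule $L^2(\cY)$, with left action through
$\alpha$ and right action through $\beta$. Let $(K_j)$ consist of the following
bimodules.
\begin{enumerate}
\item The set $\cY\subset Y$ or its complement is $Y_0$, $Y_\infty$, $Y_n$ or
$I_n\times O\times\R$ for a rational box $O\subset\R^n$. Both maps are the inclusion.
\item The set $\cY$ is $Y_0$ or $Y_n$, the map $\beta$ is the inclusion, and $\alpha$ is
a rational translation of $Y_0$, respectively of the factor $\R^n$.
\item The bimodule $G_0$, given by $\cY=Y_\infty$, $\alpha=\lim$ and $\beta=\mathrm{id}$.
\item For $n\geq1$, the bimodule $G_n$ given by
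\begin{gather*}
\cY=\{(k,a,s,y)\mid k\in I_n,\ a\in\wt(k),\ s\in\R,\ y\in Y_\infty\},\\
\alpha(k,a,s,y)=(k,\,p_n(y)-L_n(a),\,s)\in Y_n,\qquad\beta(k,a,s,y)=y.
\end{gather*}
\end{enumerate}
We put $B=A\ovt\mathcal B(\ell^2)$, and we identify $A$-bimodules with $B$-bimodules by
amplification.
\end{construction}

The maps $\lim$ and $p_n$ take the measure class of $Y_\infty$ to the Lebesgue class,
so these bimodules are well defined. The family is ergodic. Indeed, suppose that
the left and right actions of $h\in A$ agree on all of them. From $G_1$ we get
$h(y)=h(0,p_1(y),s)$ for almost all $y\in Y_\infty$ and $s\in\R$. So $h(0,\cdot,s)$
does not depend on $s$, and it is constant by (2). Hence $h$ is constant on
$Y_\infty$. By (3) and (4), it is then constant on $Y$.

Every $z\in Z$ gives a transformation $T_z$ of $Y_0$ and of $Y_\infty$. On $Y_0$ it is
the translation by $u(z)$. Put $w=(\ell(z|n))_n\in\Omega$. By (\ref{eq:labels}) we
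have $\sum_n4^n(w_n-u(z))^2<\infty$, so the Cameron--Martin theorem shows that
translation by $w$ preserves the class of $\gamma$. On $Y_\infty$ we set
\[T_z(\omega,s)=\Bigl(\omega+w,\ s+u(z)-\log\frac{d\gamma(\cdot+w)}{d\gamma}(\omega)\Bigr).\]
On both spaces, $T_z$ is invertible and multiplies the measure of every set by
$e^{u(z)}$. Moreover
\begin{equation}\label{eq:equivariance}
\lim T_zy=T_z\lim y\quad\text{and}\quad p_n(T_zy)=p_n(y)+L_n(\delta_{z|n}).
\end{equation}

We now study an arbitrary object. Let $X$ be the $A$-bimodule of some
$\psi\in\cS(B)$, and disintegrate it over $Y$ as a right module. If $\nu(Y')<\infty$,
then $1_{Y'}X$ has finite right dimension, so almost all its fibers are finite
dimensional. Hence the left action on the fiber over $y$ is a direct sum of point
evaluations. We denote the countable multiset of these points by $X(y)$. The same
notation applies to every bimodule with such fibers. Such a bimodule is determined
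by $y\mapsto X(y)$, and $(X'\otimes X)(y)=\bigsqcup_{y'\in X(y)}X'(y')$.

\begin{proposition}\label{prop:displacements}
Take an object of $\cS(B;(K_j))$, with endomorphism $\psi$ and $A$-bimodule $X$. Then
$X(y)\subset Y_\infty$ for almost every $y\in Y_\infty$. Consider the multiset
\[\Delta(y)=\{\omega(y)-\omega(y')\mid y'\in X(y)\}\subset\Omega .\]
\begin{enumerate}
\item There is a countable multiset $\{u_i\}\subset\R$ such that $X(y)=\{y-u_i\}$ for
almost every $y\in Y_0$. We have $\Mod(\psi)=\sum_ie^{u_i}$.
\item Each $u_i$ belongs to $\lim\Delta(y)$ for all $y$ in a subset of $Y_\infty$ of
positive measure.
\item For every $n$ there is a function $m_n:I_n\to\N\cup\{\infty\}$ such that, as
multisets,
\[p_n(\Delta(y))\subset\bigsqcup_{k\in I_n}m_n(k)\cdot L_n(\wt(k))
\quad\text{for almost every }y\in Y_\infty .\]
Here $m_n(k)$ is a multiplicity.
\item If the object has a conjugate, then $\{u_i\}$ is finite, we have
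$\lim\Delta(y)=\{u_i\}$ almost everywhere, and we can take equality in (3).
\end{enumerate}
\end{proposition}
\begin{proof}
We apply lemma \ref{lem:necessary} to each of the $K_j$. For a set $\cY$ of the
first kind it gives $1_\cY X=1_\cY X1_\cY$, and the same for the complement. So the
left and right actions of $1_\cY$ on $X$ agree. Hence $X$ is a direct sum of
bimodules $X_0$, $X_\infty$ and $X_n$ over the pieces of $Y$, and the two actions of
$L^\infty(\R^n)$ on $X_n$ agree. The translations come with their inverses. So $X_0$
and $X_n$ are invariant under conjugation by rational translations, up to
isomorphism.

(1) For a bounded rational interval $O$, the number of $y'\in X(y)$ with $y-y'\in O$
is finite, and it is invariant under rational translations of $y\in Y_0$. So it is
essentially constant. This gives the $u_i$. The formula for $\Mod(\psi)$ follows from
$\int\sum_ih(y-u_i)e^ydy=\sum_ie^{u_i}\int h(y)e^ydy$.

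(2) In $\overline{G_0}\otimes X\subset X\otimes\overline{G_0}$, restrict the left action
to $L^\infty(Y_0)$ along $\lim$. The first bimodule then contains $X_0$. The second
one is $X_\infty$, with both actions through $\lim$. The difference of the right and
the left coordinate is a self-adjoint operator that has the eigenvalue $u_i$ on
$X_0$. So it has this eigenvalue on $X_\infty$, which is (2).

(3) We have $G_n=L^2(\R)\otimes_\C G_n^\flat$, where the left coordinate $s$ acts on
$L^2(\R)$ and where $G_n^\flat$ is the $L^\infty(I_n\times\R^n)$-$L^\infty(Y_\infty)$
bimodule with
\[G_n^\flat(y)=\{(k,p_n(y)-L_n(a))\mid k\in I_n,\ a\in\wt(k)\}.\]
So $X_n\otimes G_n$ is obtained by restricting the right action on $X_n$ to
$L^\infty(I_n\times\R^n)$, and then tensoring with $G_n^\flat$. After this
restriction, $X_n$ is a module over $L^\infty(Y_n\times I_n)$. It is determined by a
multiplicity function $\mu(k,x,s;k')\in\N\cup\{\infty\}$. By translation invariance,
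$\mu$ does not depend on $x\in\R^n$.

Disintegrate $G_n\otimes X\subset X\otimes G_n$ over the left coordinate $s$. Fix one
$s$ outside the exceptional null set, and put $m_n(k')=\mu(0,s;k')$. Then cut on the
left to $k=0$ and take the fiber over $y\in Y_\infty$. Since $\wt(0)=\{0\}$, we obtain
\[\{p_n(y')\mid y'\in X(y)\}\subset
\bigsqcup_{k'}m_n(k')\cdot\{p_n(y)-L_n(a)\mid a\in\wt(k')\}.\]

(4) Now the inclusions of lemma \ref{lem:necessary} are isomorphisms. For $G_n$ this
gives equality in (3). For $G_0$ it gives $\lim X(y)=X(\lim y)$, i.e.\
$\lim\Delta(y)=\{u_i\}$.

It remains to prove finiteness. By (\ref{eq:conj}), every $x\in\psi(1)B$ satisfies
$x=\psi(r^*\bar\psi(x))\bar r$, and hence
\[xx^*\leq\|\bar r\|^2\psi(\Phi(xx^*)).\]
Apply this to the projection $x_i$ onto the summand of $X_0$ that belongs to $u_i$.
It commutes with $\psi(B)$, and $b\mapsto x_i\psi(b)$ is faithful on $B1_{Y_0}$. So the
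central element $\Phi(x_i)$ is at least $\|\bar r\|^{-2}$ on $Y_0$. As
$\sum_i\Phi(x_i)\leq r^*r$, there are only finitely many $i$.
\end{proof}

\section{Applications}
\subsection{One-sided fundamental groups}\label{sub:onesided}
\begin{proof}[Proof of theorem \ref{thm:B}]
\emph{Step 1: the conditions are necessary.}

The set $\Fs(M)$ contains $1$, and it is closed under products and under convergent
sums. If it contains some $t<1$, it is all of $(0,\infty)$, because every positive
number is a sum of powers of $t$, see \cite[section 10]{Io11}. Fix a countable weakly
dense unital $*$-subalgebra $M_0\subset M$ over $\Q(i)$. A homomorphism $\theta$ from
$M$ into a finite corner of $M^\infty=M\ovt\mathcal B(\ell^2)$ is the same as a map
$M_0\to L^2(M^\infty)$ that satisfies $\|\theta(x)\|\leq\|x\|$, the $*$-algebra
relations, and $(\theta(x)|\theta(1))=\tau(x)\|\theta(1)\|_2^2$. These conditions are
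closed, and $\Tr\theta(1)=\|\theta(1)\|_2^2$ is continuous. So $\Fs(M)$ is analytic.

The hyperfinite factor realizes $(0,\infty)$. From now on, let $S\subset[1,\infty)$ be
as in the statement. Take the one-sided variant of construction
\ref{constr:trees} with $\Xi=\log S$, and let $M$ be given by theorem
\ref{thm:bimodules}.

\emph{Step 2: $S\subset\Fs(M)$.}

Let $z\in Z$. Extend $T_z$ to an injective map $Y\to Y$ by
\[T_z(k,x,s)=(k+\delta_{z|n},\,x,\,s+u(z))\quad\text{on }Y_n.\]
It induces an isomorphism $\psi$ of $B$ onto $B1_{T_zY}$, with $\Mod(\psi)=e^{u(z)}$.
Each space $\cY$ of the construction has a non-singular isomorphism onto a subset
of itself that covers $T_z$ under both $\alpha$ and $\beta$. In the first three cases
this is $T_z$ itself. For $G_n$, by (\ref{eq:equivariance}), it is
\[(k,k,s,y)\mapsto(k+\delta_{z|n},\,k+\delta_{z|n},\,s+u(z),\,T_zy).\]
Lemma \ref{lem:sufficient}(1) applies to the induced isometries of the $L^2(\cY)$.
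So $e^{u(z)}\in\Fs(M)$.

\emph{Step 3: $\Fs(M)\subset S$.}

Take a nonzero object and apply proposition \ref{prop:displacements}. For almost
every $y$ and every $w\in\Delta(y)$, we have $p_n(w)=L_n(a_n)$ with $a_n\in I_n$. As
$L_n$ is injective, $\pi(a_{n+1})=a_n$. So all the $a_n$ are sums of the same number
$m\geq0$ of basis vectors, and we can match these from each level to the next.
Because $Z$ is closed, we find $z_1,\dots,z_m\in Z$ with $a_n=\sum_l\delta_{z_l|n}$ for
all $n$. Hence
\[\lim w=\lim_n\sum_l\ell(z_l|n)=\sum_lu(z_l)\in\log S.\]
By part (2) of the proposition, every $e^{u_i}$ lies in $S\subset[1,\infty)$. So
$\Mod(\psi)=\sum_ie^{u_i}$ is a nonempty finite sum, and it belongs to $S$.
\end{proof}

For example, let $S_0\subset(2,3)$ be analytic but not Borel. The unital semiring that
it generates meets $(2,3)$ in $S_0$. So it is a one-sided fundamental group that is
not Borel.

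\subsection{Jones indices}
Write $\lambda>4$ as $\lambda=2+e^u+e^{-u}$ with $u>0$, and consider the odd quantum
integers
\[d_k(\lambda)=\sum_{j=-k}^ke^{ju}.\]
So $d_0(\lambda)=1$, $d_1(\lambda)=\lambda-1$ and $d_2(\lambda)=\lambda^2-3\lambda+1$.
For $S\subset(4,\infty)$, let $\mathcal D(S)$ be the set of nonempty finite sums of
finite products of numbers $d_k(\lambda)$, with $k\in\N$ and $\lambda\in S$.

\begin{theorem}\label{thm:index}
For every nonempty analytic set $S\subset(4,\infty)$, there is a separable II$_1$
factor $M$ whose nonzero finite index bimodules have exactly the right dimensions
in $\mathcal D(S)$, and such that
\[S\subset\cC(M)\subset\cI(M)\subset\mathcal D(S).\]
\end{theorem}
\begin{proof}
Take the two-sided variant of construction \ref{constr:trees} with
$\Xi=\{u>0\mid2+e^u+e^{-u}\in S\}$, and let $M$ be given by theorem
\ref{thm:bimodules}. Write $\lambda(z)=2+e^{u(z)}+e^{-u(z)}$.

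In the first three steps we fix $z\in Z$. We put $u=u(z)$ and $q=e^{-u/2}$, and we let
$\cT$ be the category of finite dimensional unitary representations of
$\SO_q(3)$, i.e.\ the integer spin representations of $\SU_q(2)$. We use the following
facts, see \cite[chapter 2]{NT13}. The weight space decomposition
$U=\bigoplus_{j\in\Z}U_j$ is a unitary tensor functor to $\Z$-graded Hilbert spaces. The
irreducible objects are the $U^k$, $k\in\N$, and $U^k$ has the weights $-k,\dots,k$,
each with multiplicity one. The partial trace
$x\mapsto(1\otimes R^*)(x\otimes1)(1\otimes R)$ is the slice map by $\Tr(\rho\,\cdot)$,
where $\rho$ acts on $U_j$ as $e^{ju}$. This fixes our sign convention for weights. In
particular $d(U^k)=d_k(\lambda(z))$.

\emph{Step 1: $\cT$ acts on the right $A$-modules, and $\Tr$ is a module trace.}

We treat the pieces of $Y$ separately. For a module $\cH$ over $Y_0$ or $Y_\infty$, let
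$T_z\cH$ be the same Hilbert space, where a function $h$ acts as $h\circ T_z$. Set
\begin{equation}\label{eq:torus}
\cH\triangleleft U=\bigoplus_jT_z^j\cH\otimes_\C U_j .
\end{equation}
We have $\End(T_z^j\cH)=\End(\cH)$ and $\Tr_{T_z^j\cH}=e^{ju}\Tr_\cH$. Together with the
formula for the partial trace, this is the module trace condition.

For $Y_n$, write $I_n=\N\times I'$, where the first coordinate belongs to $z|n$. On the
part of $Y_n$ where this coordinate is $k$, replace $s$ by $s-\log d(U^k)$. This
identifies $L^\infty(Y_n)$ with $\ell^\infty(\N)\ovt A'$, where $k\in\N$ has mass $d(U^k)$
and $A'=L^\infty(I'\times\R^n\times\R)$. A module over $Y_n$ is a sequence
$\cH=(\cH_k)$ of $A'$-modules. It is the same as the unitary representation
\[\widehat\cH=\bigoplus_k\cH_k\otimes_\C U^k\]
of $\SO_q(3)$ together with a commuting action of $A'$. We let $\cH\triangleleft U$
correspond to the tensor product representation $\widehat\cH\otimes_\C U$. In this
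picture $\Tr_\cH(x)$ is the trace of $\rho x$ as an operator on the $A'$-module
$\widehat\cH$. Since $\rho$ is multiplicative under tensor products, the module trace
condition holds here too.

\emph{Step 2: every $K_j$ is equivariant.}

This is clear for the bimodules of the first two kinds. On $Y_n$ they only involve
the coordinate $\R^n$, and the translations of $Y_0$ commute with $T_z$.

Tensoring with $G_0$ is the pull-back of modules along $\lim:Y_\infty\to Y_0$. By
(\ref{eq:equivariance}), the Koopman unitary of $T_z$ on $L^2(Y_\infty)$ and its powers
make this functor commute with the $T_z^j$. So it is a unitary module functor for
(\ref{eq:torus}).

Let $\cT$ act on the $L^\infty(\R^n)$-modules by formula (\ref{eq:torus}), where $T_z$ is
now the translation by $L_n(\delta_{z|n})$. Tensoring with $G_n$ is the composition of a
functor $F$ from modules over $Y_n$ to modules over $\R^n$, and the pull-back along
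$p_n$. The pull-back is a unitary module functor, for the same reason as before.
The functor $F$ forgets the coordinate $s$, and it replaces the part over $k\in I_n$
by its translates by the $L_n(a)$, $a\in\wt(k)$. So if $\cH$ lies over one point
$k'\in I'$, then
\[F(\cH)=\bigoplus_{a'\in\wt(k')}\widehat\cH,\]
where the vectors of weight $j$ in the summand $a'$ are translated by
$L_n(a')+jL_n(\delta_{z|n})$. Weights add under tensor products. Hence the identity
map of $\bigoplus_{a'}\widehat\cH\otimes_\C U$ is an isomorphism
$F(\cH\triangleleft U)\to F(\cH)\triangleleft U$. It is natural and multiplicative, so $F$
is a unitary module functor.

\emph{Step 3: $\lambda(z)\in\cC(M)$.}

Lemma \ref{lem:sufficient}(2) and theorem \ref{thm:bimodules} give a unitary tensor
functor from $\cT$ to the finite index $M$-bimodules, under which $U$ gets right
dimension $d(U)$. Letting $z$ vary, we see that every element of $\mathcal D(S)$ is the
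right dimension of a finite index bimodule.

The image of $U^1$ does not contain $L^2(M)$. Otherwise $X_{U^1}$ would contain
$L^2(A)$, whereas $\triangleleft\,U^1$ maps the modules over $0\in I_1$ to modules over
$\delta_{z|1}$. The tensor product of the spin $\frac12$ representation with its
conjugate is a Q-system in $\cT$, with underlying object $U^0\oplus U^1$. Its image is
therefore a connected Q-system of $M$-bimodules. Such a Q-system is of the form
$L^2(M_1)$, for an irreducible inclusion of II$_1$ factors $M\subset M_1$, see
\cite{Lo94,JP19}. Its index is $1+d_1(\lambda(z))=\lambda(z)$. The downward basic
construction \cite[corollary 3.1.9]{Jo83} gives an irreducible subfactor of $M$ with
the same index.

\emph{Step 4: a nonzero object with a conjugate satisfies $\Mod(\psi)\in\mathcal D(S)$.}

Apply proposition \ref{prop:displacements}(4) and fix $y\in Y_\infty$ outside the
exceptional null sets. Write $\Delta(y)=\{w^1,\dots,w^d\}$. Then
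\[\Mod(\psi)=\lim_n\sum_i\exp(w^i_n).\]
For every $n$ we have $p_n(w^i)=L_n(a_n^i)$, where $a_n^1,\dots,a_n^d$ are the weights of
a $d$-dimensional representation $\kappa_n$ of the compact group $\SO(3)^{Z_n}$. Since
$\pi(a_{n+1}^i)=a_n^i$, the representation $\kappa_n$ is equivalent to the restriction
of $\kappa_{n+1}$ along the diagonal embedding $\SO(3)^{Z_n}\to\SO(3)^{Z_{n+1}}$.

So the number of irreducible summands of $\kappa_n$ does not increase with $n$, and it
is constant for $n\geq n_0$. For such $n$, every irreducible summand of $\kappa_{n+1}$
remains irreducible under restriction. A tensor product of two nontrivial
irreducible representations of $\SO(3)$ is reducible. Hence $\sigma\mapsto\sigma|n$ is
injective on the support of the highest weight $k$ of such a summand, and the
restriction has highest weight $\pi(k)$.

We can therefore match the summands from each level to the next. Because $Z$ is
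closed, each of the resulting sequences of highest weights has the form
$\sum_{l=1}^mk_l\delta_{z_l|n}$, $n\geq n_0$, where $z_1,\dots,z_m\in Z$ have distinct
segments $z_l|n_0$. Its contribution to $\sum_i\exp(w_n^i)$ is
\[\prod_{l=1}^m\ \sum_{j=-k_l}^{k_l}e^{j\ell(z_l|n)}\ \longrightarrow\
\prod_{l=1}^md_{k_l}(\lambda(z_l)).\]
This proves step 4.

Finally, if $N\subset M$ has finite index, then $L^2(\langle M,e_N\rangle)$ is a finite
index $M$-bimodule of right dimension $[M:N]$. So $\cI(M)\subset\mathcal D(S)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:A}]
Let $M$ be a separable II$_1$ factor. Its II$_1$ subfactors, and the irreducible ones
among them, form Borel sets for the Effros Borel structure. The maps
$N\mapsto\|E_N(x)\|_2$ are Borel. By \cite[theorem 2.2]{PP86},
\[[M:N]^{-1}=\inf\{\|E_N(x)\|_2^2/\|x\|_2^2\mid x\in M_+,\ x\neq0\},\]
and a countable $\|\cdot\|_2$-dense set of $x$ suffices. So the index is a Borel
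function, and $\cC(M)$ and $\cI(M)$ are analytic.

Conversely, let $S\subset(k,k+1)$ be analytic. If $S$ is empty, take the factor of
\cite{Va09}, whose indices are all integers. Otherwise take $M$ as in theorem
\ref{thm:index}. For $\lambda\in S$ we have $k-1<d_1(\lambda)<k$, and
\[d_j(\lambda)\geq d_2(\lambda)>k^2-3k+1\geq k+1\quad\text{for all }j\geq2.\]
A sum or a product of two numbers larger than $k-1$ exceeds $k+1$. So an element of
$\mathcal D(S)$ below $k+1$ is an integer, or it is $\lambda-1+c$ with $\lambda\in S$ and
$c\in\N$. It lies in $(k,k+1)$ only in the second case and with $c=1$. We conclude
that
\[\cC(M)\cap(k,k+1)=\cI(M)\cap(k,k+1)=S.\qedhere\]
\end{proof}

\end{document}
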